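\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Conjecture}[equation]{Conjecture}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\bM}{\mathbf M}
\newcommand{\bL}{\mathbf L}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathfrak M^\bullet}
\newcommand{\Nreg}{\mathfrak M^{\bullet\operatorname{reg}}_0}
\newcommand{\ve}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tHom}{\operatorname{top}}
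\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\DTr}{\operatorname{DTr}}
\newcommand{\vin}{\operatorname{in}}
\newcommand{\vout}{\operatorname{out}}
\newcommand{\st}{{\operatorname{s}}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}

\begin{document}
\title[Quiver varieties and orbit closures]
{Quiver varieties and singularities of orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiplicities of simple modules in standard modules of a quantum loop
algebra of type $ADE$ are governed by closures of strata in affine
graded/cyclic quiver varieties. We prove that these closures are
irreducible and normal, with rational singularities, for every value of
the parameter. The same method shows that all orbit closures of modules
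over an algebra of finite representation type are normal and
Cohen-Macaulay, and have rational resolutions, in any characteristic.
This includes Dynkin quivers of type $E$. For representation-directed
algebras in characteristic $0$ we also show that rank conditions
generate the ideals of orbit closures.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $\mathfrak g$ be a complex simple Lie algebra of type $ADE$, and
consider its quantum loop algebra at a parameter $\ve\in\C^*$.
Nakajima \cite{Na04} determined the multiplicity of a simple module
$L(Q)$ in a standard module $M(P)$ by analogs $Z_{PQ}(t)$ of
Kazhdan-Lusztig polynomials. They record the local intersection
cohomology of closures of strata $\Nreg(V,W)$ in affine graded/cyclic
quiver varieties. These closures therefore take the place of Schubert
varieties.

The basic theorem on the geometry of Schubert varieties says that they
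are normal and Cohen-Macaulay, with rational singularities (see
\cite{BK}). Our first aim is to prove its counterpart. The notation is
recalled in \S\ref{sec:quiver}.

\begin{Main}\label{thm:A}
Let $\ve\in\C^*$ be arbitrary and let $(V,W)$ be $l$-dominant.

\textup{(1)} The variety $\N(V,W)$ is nonempty and irreducible, and
$\Nreg(V,W)$ is dense in $\N_0(V,W)$.

\textup{(2)} The scheme-theoretic quotient $\mu^{-1}(0)/\!\!/G_V$ is
reduced. The variety $\N_0(V,W)$ is normal and Cohen-Macaulay, and has
rational singularities.
\end{Main}

Every stratum comes from an $l$-dominant pair, so this covers all
closures of strata. Part~(1) settles the connectedness of strata, left
open at roots of unity in \cite[\S8]{Na04}. It also implies that
$[M(P):L(Q)]\ne0$ exactly when $Q\le P$ (Corollary~\ref{cor:BGG}). The
dictionary with Kazhdan-Lusztig theory now reads as follows.
\begin{center}
\begin{tabular}{|c|c|}
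\hline
stratum $\Nreg(V,W)$ & Schubert cell\\
$\N_0(V,W)$ & Schubert variety\\
$\N(V,W)$ & Bott-Samelson resolution\\
comparison of dimension vectors & Bruhat order\\
\hline
\end{tabular}
\end{center}
For $\ve=\pm1$ we have the original quiver varieties, whose normality
is due to Crawley-Boevey \cite{CB}. For $\ve$ not a root of unity, the
connectedness of $\N(V,W)$ is in \cite[\S5.5]{Na01}.

Hernandez-Leclerc \cite{HL} found that, for suitable $W$, the strata are
the orbits in a space of representations of a Dynkin quiver. So
Theorem~\ref{thm:A} answers an old question on the singularities of
their closures. Our second aim is to answer this question in its
general form.

Let $A$ be a finite dimensional algebra over an algebraically closed
field $\kk$. The modules isomorphic to a given finite dimensional
module $M$ form an orbit $O_M$ in the variety of modules. A projective
birational morphism $\pi\colon\M\to Z$ with $\M$ nonsingular is called a
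{\it rational resolution\/} if $\pi_*\cO_\M=\cO_Z$ and
$R^p\pi_*\cO_\M=R^p\pi_*\omega_\M=0$ for $p>0$. Then $Z$ is normal, and
it is Cohen-Macaulay by Grothendieck duality.

\begin{Main}\label{thm:B}
Suppose that $A$ has only finitely many indecomposable modules up to
isomorphism. Then every orbit closure $\overline{O_M}$ has a rational
resolution. In particular it is normal and Cohen-Macaulay.
\end{Main}

There is no assumption on the characteristic. For $A=\kk[x]/(x^n)$ the
normality is the theorem of Kraft-Procesi \cite{KP} and Donkin
\cite{Do90} on nilpotent conjugacy classes. Equioriented quivers of
type $A$ were treated by Abeasis-Del~Fra-Kraft \cite{ADK} and
Lakshmibai-Magyar \cite{LM}, all quivers of types $A$ and $D$ by
Bobi\'nski-Zwara \cite{BZ1,BZ2}, and Brauer tree algebras by
Skowro\'nski-Zwara \cite{SZ}. In type $E$ the result was known for
special families of orbits \cite{Su,LW}. For general $A$ of finite type
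Zwara \cite{Zw02} proved that orbit closures are unibranch. To our
knowledge their normality was open, already for quivers of type $E$;
see the survey \cite{Zw11}. The conclusion fails for the Kronecker
quiver \cite{Zw03}.

We also find the equations. For each indecomposable module $U$ choose a
minimal projective presentation $f_U\colon P'_U\to P_U$. As a module
$M'$ varies with fixed dimension vector, $\Hom_A(f_U,M')$ is a matrix of
regular functions. An algebra of finite representation type is {\it
representation-directed\/} if its Auslander-Reiten quiver has no
oriented cycles. Path algebras of Dynkin quivers are examples.

\begin{Main}\label{thm:C}
Let $A$ be basic and representation-directed, and let
$\operatorname{char}\kk=0$. Put $r_U=\operatorname{rank}\Hom_A(f_U,M)$.
The prime ideal of $\overline{O_M}$ in the scheme of representations of
$A$ is generated by the minors of size $r_U+1$ of the matrices
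$\Hom_A(f_U,M')$.
\end{Main}

In other words, the rank schemes of Riedtmann-Zwara \cite{RZ} are
reduced. They proved this for quivers of type $A$, extending \cite{LM}.

All three theorems come from one statement, Theorem~\ref{thm:key}. The
variety $\N(V,W)$ is built from the stable points of $\mu^{-1}(0)$,
while $\N_0(V,W)$ is built from all of them. The unstable locus may
contain whole irreducible components. We show that it nevertheless
contributes nothing to the equivariant cohomology of the Koszul complex
of $\mu$, as long as the weights of the coefficients are bounded by the
exponents $u_{i,a}$ of the $l$-weight.

We begin by stratifying the unstable locus and filtering local
cohomology, following Van~den~Bergh \cite{VdB}, Teleman \cite{Te} and
Halpern-Leistner \cite{HaL}. In those works a stratum is discarded by
looking at the weights of a destabilizing one-parameter subgroup. Here
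that would require the positivity of a quadratic form, which fails
already in type $D_4$ (Remark~\ref{rem:form}). The new step is an
induction on the destabilizing subrepresentation by Hecke
correspondences. The relative canonical bundle of the correspondence
changes the weights by exactly the amount by which the bound changes.
The induction needs only one fact: without framing, no nonzero
dimension vector is $l$-dominant.

To pass to orbit closures we use the projective quotient algebra of
Crawley-Boevey and Sauter \cite{CBS}, which generalizes constructions in
\cite{HL,CFR}. The resolution in Theorem~\ref{thm:B} comes from their
work; what is new is the calculation of its cohomology.

Here is the plan. Graded and cyclic quiver varieties are reviewed in
\S\ref{sec:quiver}. In \S\ref{sec:vanish} we state the comparison
theorem for translation quivers and deduce vanishing theorems from it.
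Its proof occupies \S\ref{sec:proof1} and \S\ref{sec:proof2}.
Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in
\S\ref{sec:strata}, \S\ref{sec:orbit} and \S\ref{sec:eq}. We end with a
conjecture in \S\ref{sec:conj}.

\section{Graded and cyclic quiver varieties}\label{sec:quiver}

In this section the ground field is $\C$, and we follow \cite{Na04}. Let
$I$ be the set of vertices of the Dynkin diagram. We write $j\sim i$ for
adjacent vertices. Let $V$, $W$ be finite dimensional
$I\times\C^*$-graded vector spaces, and put $v_{i,a}=\dim V_i(a)$,
$w_{i,a}=\dim W_i(a)$. Let $\bM^\bullet$ be the space of collections of
linear maps
\begin{gather*}
 B_{ji}\colon V_i(a)\to V_j(a\ve^{-1})\quad(j\sim i),\\
 \alpha_i\colon W_i(a)\to V_i(a\ve^{-1}),\qquad
 \beta_i\colon V_i(a)\to W_i(a\ve^{-1}).
\end{gather*}
Fix signs $\epsilon_{ij}=-\epsilon_{ji}$ and form
\begin{equation}\label{eq:cpx}
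 V_i(a\ve)\xrightarrow{\sigma_{i,a}}
 \bigoplus_{j\sim i}V_j(a)\oplus W_i(a)
 \xrightarrow{\tau_{i,a}}V_i(a\ve^{-1}),
\end{equation}
where $\sigma_{i,a}$ has components $B_{ji}$, $\beta_i$, and
$\tau_{i,a}$ has components $\epsilon_{ij}B_{ij}$, $\alpha_i$. Set
$\mu=(\tau_{i,a}\sigma_{i,a})_{i,a}$ and
\[
 u_{i,a}=u_{i,a}(V,W)
 =w_{i,a}+\sum_{j\sim i}v_{j,a}-v_{i,a\ve}-v_{i,a\ve^{-1}}.
\]
The pair $(V,W)$ is {\it $l$-dominant\/} if all $u_{i,a}\ge0$.

A point is {\it stable\/} if $\operatorname{Ker}\beta$ contains no
nonzero $B$-invariant graded subspace. With
$G_V=\prod\GL(V_i(a))$ we have a projective morphism
\[
 \pi\colon\N(V,W)=\mu^{-1}(0)^\st/G_V\longrightarrow
 \N_0(V,W)=\mu^{-1}(0)/\!\!/G_V .
\]
The free closed orbits form an open subset $\Nreg(V,W)$ of $\N_0(V,W)$,
over which $\pi$ is an isomorphism. Extension by zero embeds
$\N_0(V,W)$ as a closed subvariety of a variety $\N_0(\infty,W)$, whose
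strata are the nonempty $\Nreg(V,W)$. These occur only for $l$-dominant
pairs.

We need three more facts from \cite[\S\S4, 5, 8]{Na04}.

(a) The differential of $\mu$ is surjective on $\mu^{-1}(0)^\st$. The
variety $\N(V,W)$ has pure dimension $d(m,m)$, where $m=(v,w)$ and $d$ is
the bilinear form
\[
\begin{split}
 d(m^1,m^2)&=\sum_{i,a}
  \left(v^1_{i,a\ve}u^2_{i,a}+w^1_{i,a\ve}v^2_{i,a}\right)\\
 &=\sum_{i,a}
  \left(u^1_{i,a}v^2_{i,a\ve^{-1}}+v^1_{i,a}w^2_{i,a\ve^{-1}}\right).
\end{split}
\]

(b) Fix $i\in I$ and integers $n_a\ge0$. Let $V'$ be obtained from $V$ by
lowering $v_{i,a\ve^{-1}}$ by $n_a$. The locus in $\N(V,W)$ where
$\dim\operatorname{Coker}\tau_{i,a}=n_a$ for all $a$ is a fiber bundle
over an open subset of $\N(V',W)$. Its fiber is the product of the
Grassmannians of $n_a$-planes in spaces of dimension
$u_{i,a\ve^{-2}}(V',W)$.

(c) Let $P_i(z)=\prod_a(1-az)^{w_{i,a}}$. Then
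\begin{equation}\label{eq:mult}
 [M(P):L(Q)]=\sum_{[V]}\dim H^*\bigl(i_0^!\,IC(\Nreg(V,W))\bigr),
\end{equation}
where $i_0$ is the inclusion of the origin, and the sum is over those
$V$ for which $Q_i(z)=\prod_a(1-az)^{u_{i,a}(V,W)}$ for all $i$. By
definition, $Q\le P$ means that such a graded vector space $V$ exists.

\section{Translation quivers: A vanishing theorem}\label{sec:vanish}

From now on $\kk$ is an algebraically closed field of any
characteristic. Modules over algebraic groups are rational. If a group
$G$ acts on a variety $Y$ and $\mathcal E$ is a bounded complex of
equivariant quasi-coherent sheaves, $H^*_G(Y,\mathcal E)$ denotes its
hypercohomology on the stack $[Y/G]$. It commutes with filtered direct
limits.

\subsection{Definition}
An arrow $h$ of a quiver goes from $\vout(h)$ to $\vin(h)$.

\begin{Definition}
A {\it framed translation quiver\/} is a locally finite quiver $\Gamma$
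without loops, together with
\begin{enumerate}
\item a decomposition $X\sqcup F$ of its set of vertices;
\item a subset $X'\subset X$ and an injective map $X'\to X$,
$x\mapsto x^-$;
\item for each arrow $h$ starting at a vertex $x\in X'$, a linear
combination $h^*$ of arrows from $\vin(h)$ to $x^-$.
\end{enumerate}
We require, for each $x\in X'$, that the $h^*$ with $\vout(h)=x$ form a
basis of the span of all arrows ending at $x^-$.
\end{Definition}

Oriented cycles are allowed, and so is $x^-=x$.

Let $V$ be a finite dimensional vector space graded by $X\sqcup F$. We
put $V_{x^-}=0$ for $x\in X\setminus X'$, and
\begin{gather*}
 \bM=\bM(V)=\bigoplus_h\Hom(V_{\vout(h)},V_{\vin(h)}),\qquad
 G=G_V=\prod_{x\in X}\GL(V_x),\\
 E_x=E_x(V)=\bigoplus_{\vout(h)=x}V_{\vin(h)},\qquad
 \bL=\bigoplus_{x\in X}\Hom(V_x,V_{x^-}).
\end{gather*}
A point of $\bM$ gives maps
$V_x\xrightarrow{\sigma_x}E_x\xrightarrow{\tau_x}V_{x^-}$, with
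components $h$ and $h^*$ respectively. Define $\mu\colon\bM\to\bL$ by
$\mu_x=\tau_x\sigma_x$. Let $K=K_V$ be its Koszul complex, with
$\cO_\bM\otimes\Wedge^j\bL^*$ in degree $-j$. Set
\[
 u_x(V)=\dim E_x-\dim V_x-\dim V_{x^-}\qquad(x\in X).
\]
We shall assume the following condition on $\Gamma$:
\begin{equation}\label{eq:P}
\begin{minipage}{0.75\textwidth}
If $S\ne0$ is supported on $X$, then $u_x(S)<0$ for some $x\in X$.
\end{minipage}
\end{equation}

For $J\subset X$ let $\bM^J\subset\bM$ be the open set of representations
with no nonzero subrepresentation supported on $J$. Thus
$\bM^x=\bM^{\{x\}}$ is the locus where $\sigma_x$ is injective. Points of
$\bM^\st=\bM^X$ are called {\it stable}.

We can merge $F$ into a single vertex of dimension $1$, replacing arrows
by their components in bases of the $V_z$ ($z\in F$). King's theory
\cite{Ki} for the merged quiver shows that $\bM^\st\to\bM^\st/G$ is a
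principal bundle, and that its base is projective over $\Spec R$, where
$R=\kk[\bM]^G$.

Write weights of $G$ as $(\lambda_{x,j})$, $1\le j\le\dim V_x$, so that
the weights of $V_x$ are coordinate vectors.

\begin{Definition}
A $G_V$-module is {\it $V$-bounded\/} if all its weights satisfy
$\lambda_{x,j}\le u_x(V)$ for all $x$, $j$. It is {\it nonpositive\/} if
they satisfy $\lambda_{x,j}\le0$.
\end{Definition}

\begin{Theorem}\label{thm:key}
Assume \eqref{eq:P}. For every $V$ and every $V$-bounded module $N$, the
restriction
\[
 H^*_G(\bM,K\otimes N)\longrightarrow H^*_G(\bM^\st,K\otimes N)
\]
is an isomorphism.
\end{Theorem}

We postpone the proof and first draw the consequences.

\subsection{Consequences}
For the application to algebras we must allow higher order terms. Let
$\rho_x$ ($x\in X'$) be the sum of the quadratic relation $\mu_x$ and a
linear combination of paths of length at least $3$ from $x$ to $x^-$. We
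get a map $\rho\colon\bM\to\bL$ and its Koszul complex $K(\rho)$. Let
$\Lambda$ be an open and closed subscheme of $\rho^{-1}(0)$. We assume:
\begin{equation}\label{eq:T}
\begin{minipage}{0.75\textwidth}
The differential of $\rho$ is surjective on
$\Lambda^\st=\Lambda\cap\bM^\st$. Moreover, either $\rho=\mu$ or all
points of $\Lambda$ are nilpotent representations.
\end{minipage}
\end{equation}
Then $\M=\Lambda^\st/G$ is nonsingular. A finite dimensional $G$-module
$N$ defines a vector bundle on $\M$, also denoted by $N$.

\begin{Theorem}\label{thm:vanish}
Assume \eqref{eq:P} and \eqref{eq:T}. Let $N$ be a finite dimensional
$V$-bounded module, of dimension $1$ if $\operatorname{char}\kk>0$.

\textup{(1)} $H^p(\M,N)=0$ for $p>0$, and
$(\kk[\bM]\otimes N)^G\to H^0(\M,N)$ is surjective.

\textup{(2)} If $\operatorname{char}\kk=0$, then
$H^0(\M,N)=(\kk[\Lambda]\otimes N)^G$.
\end{Theorem}

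\begin{proof}
{\it Step 1.} We show that $H^p_G(\bM,K(\rho)\otimes N)$ is zero for
$p>0$, and is a quotient of $(\kk[\bM]\otimes N)^G$ for $p=0$. In
characteristic $0$ this is clear, and the quotient is
$(\kk[\rho^{-1}(0)]\otimes N)^G$.

In general, the modules $\kk[\bM]$ and $\Sym^j\bL^*$ have good
filtrations, by the Cauchy filtration and the fact that tensor products
preserve good filtrations. A module with a good filtration has no higher
$G$-cohomology (see \cite[II.4]{Ja}). For $j\ge1$, the degree $j$ part of
the reduced bar complex of $\Sym\bL^*$ gives an exact sequence
\begin{equation}\label{eq:bar}
 0\to\Wedge^j\bL^*\to D_j\to D_{j-1}\to\dots\to D_1\to0,
\end{equation}
where $D_n$ is a direct sum of tensor products of $n$ symmetric powers of
$\bL^*$. Hence
\[
 H^p(G,\kk[\bM]\otimes\Wedge^j\bL^*\otimes N)=0
 \qquad\text{for }p\ge\max(j,1).
\]
So the terms of $K(\rho)$ with $j\ge1$ contribute only in negative total
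degree, and the claim follows.

{\it Step 2.} Let $D\subset\Spec R$ be the image of $\Lambda$. We show
that the restriction from $\bM$ to $\bM^\st$ for $K(\rho)\otimes N$
becomes an isomorphism after localization at any point of $D$. If
$\rho=\mu$ this is Theorem~\ref{thm:key}.

Otherwise put $\rho^t(B)=t^{-2}\rho(tB)$. This is a regular map on
$\bM\times\mathbb A^1$, with $\rho^0=\mu$ and $\rho^1=\rho$. Let $C^p$ be
the equivariant local cohomology of $K(\rho^t)\otimes N$ with support in
$(\bM\setminus\bM^\st)\times\mathbb A^1$. It is a finitely generated
$R[t]$-module. Indeed, the cohomology on the stable locus is finitely
generated by projectivity, and that on the whole space is finitely
generated by \eqref{eq:bar} and the finiteness of modules of covariants.

By Theorem~\ref{thm:key}, multiplication by $t$ is bijective on $C^p$. So
the support of $C^p$ is a closed subset of $\Spec R\times\mathbb A^1$
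which misses $t=0$. It is invariant under $\prod_{z\in F}\GL(V_z)$ and
under $(B,t)\mapsto(s^{-1}B,st)$ for $s\in\kk^*$. Suppose it contains
$([B],1)$ with $B$ nilpotent. Since $B$ degenerates to $0$ under base
change at all vertices, the support contains $([0],1)$, and hence
$([0],0)$. This is a contradiction. Thus all $C^p$ vanish near
$D\times\{1\}$. The long exact sequence for multiplication by $t-1$ gives
the claim.

{\it Step 3.} The sets $\Lambda$ and
$\Lambda'=\rho^{-1}(0)\setminus\Lambda$ are closed, disjoint and
$G$-invariant. So their images in $\Spec R$ are closed and disjoint. On
$\bM^\st\setminus\Lambda'$ the complex $K(\rho)$ resolves $\cO_\Lambda$,
by \eqref{eq:T}. Steps 1 and 2 therefore prove the assertions after
localization at points of $D$. This suffices, since $H^*(\M,N)$ and
$(\kk[\Lambda]\otimes N)^G$ are supported on $D$.
\end{proof}

\begin{Corollary}\label{cor:omega}
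Assume \eqref{eq:P} and \eqref{eq:T}. Suppose that $u_x(V)\ge0$ for all
$x\in X$, and that
\begin{equation}\label{eq:in}
 \dim V_x\le\sum_{\vin(h)=x}\dim V_{\vout(h)}
\end{equation}
whenever $x\in X$ is not of the form $z^-$. Then
$R\to H^0(\M,\cO)$ is surjective, and
$H^p(\M,\cO)=H^p(\M,\omega_\M)=0$ for $p>0$.
\end{Corollary}

\begin{proof}
The trivial module is $V$-bounded. The bundle $\omega_\M$ comes from the
character $\det\bM^*\otimes\det\bL$. The exponent of $\det V_x$ in it is
\[
 \dim E_x-\sum_{\vin(h)=x}\dim V_{\vout(h)}
 -\dim V_{x^-}+\sum_{z:\,z^-=x}\dim V_z .
\]
This is $u_x(V)-u_z(V)$ if $x=z^-$. If there is no such $z$, it is at
most $u_x(V)$ by \eqref{eq:in}. So this character is also $V$-bounded.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}: Unstable strata}
\label{sec:proof1}

Let us call a nonzero graded space $S$ supported on $X$ {\it null\/} if
\[
 H^*_{G_S}(\bM(S),K_S\otimes N)=0
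\]
for every $S$-bounded module $N$. As $\bM(S)^\st$ is empty, this is
Theorem~\ref{thm:key} for $S$. In this section we reduce the theorem to
this special case.

Let $V=V^1\oplus V^2$, where $V^1\ne0$ is supported on $X$. Let
$P\subset G$ be the stabilizer of $V^1$, and put
$G'=G_{V^1}\times G_{V^2}$. Let $\bM_+\subset\bM$ consist of the points
for which $V^1$ is a subrepresentation. For a $G'$-invariant open subset
$Y_0\subset\bM(V^1)\times\bM(V^2)$, let $Y$ be its inverse image in
$\bM_+$. We identify $Y_0$ with the block diagonal points of $Y$.

\begin{Lemma}\label{lem:par}
Let $\mathcal E$ be a bounded complex of $P$-equivariant vector bundles
on $Y$. Suppose that $H^*_{G'}(Y_0,\mathcal E|_{Y_0}\otimes N')=0$ for
every $G'$-module $N'$ which is nonpositive as a $G_{V^1}$-module. Then
$H^*_P(Y,\mathcal E)=0$.
\end{Lemma}

\begin{proof}
As a $G'$-variety, $P/G'$ is the vector space
$\bigoplus_x\Hom(V^2_x,V^1_x)$. So $\mathcal A=\kk[P/G']$ is nonpositive
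for $G_{V^1}$. The Amitsur complex
$\mathcal A\to\mathcal A^{\otimes2}\to\cdots$ resolves the trivial
$P$-module, and
\[
 H^*_P(Y,\mathcal E\otimes\mathcal A^{\otimes(n+1)})
 =H^*_{G'}(Y,\mathcal E\otimes\mathcal A^{\otimes n}).
\]
It is enough to show that the right hand side vanishes for all $n\ge0$.

The projection $Y\to Y_0$ is a trivial vector bundle with fiber
$\bM_1=\bigoplus_h\Hom(V^2_{\vout(h)},V^1_{\vin(h)})$. Let $\mathcal I$
be the ideal of its zero section, and filter
$\mathcal E\otimes\mathcal A^{\otimes n}$ by powers of $\mathcal I$. The
successive quotients are
$\mathcal E|_{Y_0}\otimes\Sym^m\bM_1^*\otimes\mathcal A^{\otimes n}$.
They have no cohomology by assumption.

The scalars on $V^1$ form a central subgroup of $G'$ acting trivially on
$Y_0$. For large $m$ it has only negative weights on the direct image of
$\mathcal I^m\mathcal E\otimes\mathcal A^{\otimes n}$ to $Y_0$. So this
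complex has no equivariant cohomology either.
\end{proof}

\begin{Proposition}\label{prop:strata}
Let $J\subset X$, and suppose that every nonzero $S$ supported on $J$ is
null. Then
$H^*_G(\bM,K\otimes N)\to H^*_G(\bM^J,K\otimes N)$ is an isomorphism for
every $V$ and every $V$-bounded $N$.
\end{Proposition}

\begin{proof}
We may assume that $N$ is finite dimensional. Each point of $\bM$ has a
largest subrepresentation supported on $J$. Let $U_n$ be the open set
where its dimension is at most $n$. Thus $U_0=\bM^J$, and $U_n=\bM$ for
large $n$.

Take $V=V^1\oplus V^2$ with $V^1$ supported on $J$ and of dimension
$n>0$. Put $Y_0=\bM(V^1)\times\bM(V^2)^J$. The restriction over $U_n$ of
the proper map $G\times_P\bM_+\to\bM$ is an injective map
$G\times_PY\to U_n$. At a point of $Y$ lying over $(B^1,B^2)\in Y_0$, its
differential in the directions transversal to $Y$ is
\begin{equation}\label{eq:normal}
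 C_0=\bigoplus_{x}\Hom(V^1_x,V^2_x)\longrightarrow
 C_1=\bigoplus_h\Hom(V^1_{\vout(h)},V^2_{\vin(h)}),
\end{equation}
given by $\xi\mapsto\xi B^1-B^2\xi$. The image of an element of the
kernel is a subrepresentation of $V^2$ supported on $J$. So
\eqref{eq:normal} is injective. Hence $Z=G\times_PY$ is a nonsingular
closed subvariety of $U_n$, and its normal bundle $\mathcal N$ restricts
on $Y_0$ to the cokernel of \eqref{eq:normal}.

The set $U_n\setminus U_{n-1}$ is a finite disjoint union of such $Z$. It
is enough to show that the equivariant cohomology of $K\otimes N$ with
support in $Z$ vanishes. The only nonzero local cohomology sheaf of
$\cO_{U_n}$ along $Z$ has an exhaustive increasing filtration with
quotients
\[
 \det\mathcal N\otimes\mathsf D^m\mathcal N\quad(m\ge0),\qquad
 \mathsf D^m\mathcal N=(\Sym^m\mathcal N^*)^*.
\]
By Lemma~\ref{lem:par} we are reduced to the vanishing of
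\begin{equation}\label{eq:term}
 H^*_{G'}\bigl(Y_0,K|_{Y_0}\otimes N\otimes\det\mathcal N\otimes
 \mathsf D^m\mathcal N\otimes N'\bigr)
\end{equation}
for $N'$ nonpositive for $G_{V^1}$.

The sequence $0\to C_0\to C_1\to\mathcal N\to0$ on $Y_0$ is locally
split. So the normalized complex of the Dold-Puppe simplicial bundle
$p\mapsto\mathsf D^m(C_1\oplus C_0^{\oplus p})$ is a finite resolution of
$\mathsf D^m\mathcal N$. Its terms come from $G'$-modules which are
nonpositive for $G_{V^1}$. We may therefore absorb
$\mathsf D^m\mathcal N$ into $N'$.

The bundle $\det\mathcal N$ is the character
$\det C_1\otimes\det C_0^{-1}$, in which $\det V^1_x$ has exponent
$\dim V^2_x-\dim E_x(V^2)$. The off-diagonal blocks of $\mu$ vanish on
$Y_0$. So $K|_{Y_0}$ is the tensor product of $K_{V^1}\boxtimes K_{V^2}$
with the exterior algebra, with zero differential, on
\[
 \bigoplus_x V^1_x\otimes(V^2_{x^-})^*\ \oplus\
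 \bigoplus_x V^2_x\otimes(V^1_{x^-})^* .
\]
The $G_{V^1}$-weights of this exterior algebra satisfy
$\lambda_{x,j}\le\dim V^2_{x^-}$.

Altogether, $K_{V^1}\boxtimes K_{V^2}$ is tensored in \eqref{eq:term}
with shifts of modules whose $G_{V^1}$-weights satisfy
\[
 \lambda_{x,j}\le u_x(V)+\dim V^2_x-\dim E_x(V^2)+\dim V^2_{x^-}
 =u_x(V^1).
\]
Their composition factors have the form $N^1\boxtimes N^2$, where $N^1$
is $V^1$-bounded. Since $V^1$ is null, \eqref{eq:term} vanishes by the
K\"unneth formula.
\end{proof}

Suppose that $S\ne0$ is supported at a single vertex $x$. Then
$\bM(S)=0$ and $u_x(S)<0$, as there are no loops. The scalars act
trivially on $K_S$, and with negative weights on any $S$-bounded module.
So $S$ is null, and we obtain:

\begin{Corollary}\label{cor:one}
For $x\in X$ and $V$-bounded $N$ we have
\[
 H^*_G(\bM,K\otimes N)\cong H^*_G(\bM^x,K\otimes N).
\]
\end{Corollary}

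\begin{Remark}\label{rem:form}
The argument with scalars proves that $S$ is null whenever the quadratic
form $-\sum_x u_x(S)\dim S_x$ is positive. This does not cover all $S$.
In type $D_4$ with generic $\ve$, take dimension $1$ at $(i,\ve^{\pm1})$
for the central node $i$, and at $(j,1)$ for the three other nodes. The
form takes the value $5-6+1=0$.
\end{Remark}

\section{Proof of Theorem~\ref{thm:key}: Hecke correspondences}
\label{sec:proof2}

By Proposition~\ref{prop:strata} with $J=X$, Theorem~\ref{thm:key}
follows from the next statement.

\begin{Proposition}
Under \eqref{eq:P}, every nonzero $S$ supported on $X$ is null.
\end{Proposition}

\begin{proof}
We use induction on $\dim S$. The case $\dim S=1$ was treated above, so
let $\dim S\ge2$. Let $N$ be a finite dimensional $S$-bounded module, and
write $G=G_S$, $E_x=E_x(S)$. Choose $x$ with
\[
 c=-u_x(S)>0 .
\]
By Corollary~\ref{cor:one} it is enough to prove that
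\[
 \mathcal H=H^*_G(\bM(S)^x,K_S\otimes N)
\]
vanishes. We may assume that $\bM(S)^x\ne\emptyset$. Then
$\mathcal Q=E_x/\sigma_x(S_x)$ is a vector bundle on $\bM(S)^x$ of rank
$n-c$, where $n=\dim S_{x^-}$. In particular $n\ge c>0$, and $y=x^-$ is
defined.

{\it Step 1: the correspondence.}
There is no arrow $h\colon x\to y$, since $h^*$ would be a nonzero
combination of loops. By the definition of a translation quiver,
$\tau_x\in\Hom(E_x,S_y)$ is thus a free coordinate on $\bM(S)$,
independent of $\sigma_x$, and it records all arrows ending at $y$. So
$\mu_x=0$ cuts out transversally a nonsingular subvariety
$U\subset\bM(S)^x$. On it, $\tau_x$ is an arbitrary map
$\mathcal Q\to S_y$. We have $\mathcal H=H^*_G(U,K'\otimes N)$, where
$K'$ is the Koszul complex of $(\mu_z)_{z\ne x}$.

Let $\mathbb P$ be the space of hyperplanes $S'_y\subset S_y$, with the
line bundle $T=S_y/S'_y=\cO(1)$. Let
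$\widetilde U\subset U\times\mathbb P$ be defined by
$\operatorname{Im}\tau_x\subset S'_y$, and let
$p\colon\widetilde U\to U$ be the projection. Put
\[
 \omega=T^{-c}\otimes\det S_y\otimes\det S_x\otimes\det E_x^{-1}.
\]
Since $\widetilde U$ is the zero locus of a transversal section of
$\mathcal Q^*\otimes T$, the sheaf $\omega|_{\widetilde U}$ has a Koszul
resolution with terms
\[
 \Wedge^j\mathcal Q\otimes\det\mathcal Q^{-1}\otimes
 T^{-c-j}\otimes\det S_y\qquad(0\le j\le n-c).
\]
The terms with $j<n-c$ have no cohomology along
$\mathbb P\cong\mathbb P^{n-1}$, because $0<c+j<n$. The last term is the
canonical bundle of $\mathbb P$. Hence $Rp_*\omega=\cO_U[1-c]$. Up to a
shift of degrees, we get
\[
 \mathcal H=H^*_G(\widetilde U,K'\otimes N\otimes\omega).
\]

Fix a hyperplane $S'_y$, put $S'_z=S_z$ for $z\ne y$, and choose a
splitting $S=S'\oplus T$. We use the notation of \S\ref{sec:proof1} with
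$V^1=S'$, $V^2=T$ and $Y_0=\bM(S')^x$. Now $\omega$ is a character of
$P$. On $\bM_+$ the map $\mu$ takes values in
$\bigoplus_z\Hom(S_z,S'_{z^-})$. Let $K''$ be its Koszul complex as a map
to this smaller space, and put
\[
 \mathcal E=K''\otimes N\otimes\omega,\qquad
 Y^\circ=\bM_+\cap\bM(S)^x\subset Y .
\]
The fiber of $\widetilde U$ over the chosen point of $\mathbb P=G/P$ is
cut out transversally in $Y^\circ$ by the vanishing of
$\mu_x\colon S_x\to S'_y$. Therefore, up to a shift,
\begin{equation}\label{eq:H}
 \mathcal H=H^*_P(Y^\circ,\mathcal E).
\end{equation}

{\it Step 2: $H^*_P(Y,\mathcal E)=0$.}
For $z\in X$, the exponent of $\det S'_z$ in $\omega$ is
\[
 \delta_{zy}+\delta_{zx}-\#\{\text{arrows }x\to z\}.
\]
There are as many arrows $x\to z$ as arrows $z\to y$, and $z^-=y$ holds
only for $z=x$. So this exponent equals $u_z(S')-u_z(S)$. It follows that
$N\otimes\omega$ is $S'$-bounded.

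The complex $K''|_{Y_0}$ is $K_{S'}$ tensored with the exterior algebra
of $T\otimes(S'_{y^-})^*$, which is nonpositive for $G_{S'}$. By
induction $S'$ is null. By Corollary~\ref{cor:one}, the complex $K_{S'}$
tensored with any $S'$-bounded module has no equivariant cohomology on
$Y_0=\bM(S')^x$. Thus Lemma~\ref{lem:par} applies and gives the claim.

If $y\ne x$, then $S'_x=S_x$ and $Y^\circ=Y$, so the proof is finished.

{\it Step 3: the case $y=x$.}
Put $e=\dim E_x$, so that $c=2n-e$. The complement
$Z=Y\setminus Y^\circ$ is the locus where the map
$T\to E_x/\sigma_x(S'_x)$ vanishes. At such a point
$\operatorname{Ker}\sigma_x$ is a complement to $S'_x$. So
$Z=P\times_{G'}Y_0$. Its normal bundle is
$\mathcal N=T^*\otimes(E_x/\sigma_x(S'_x))$, of rank $e-n+1$. As in the
proof of Proposition~\ref{prop:strata}, the cohomology of $\mathcal E$
with support in $Z$ vanishes if
\[
 H^*_{G'}(Y_0,K''\otimes N\otimes\omega\otimes
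 \det\mathcal N\otimes\mathsf D^m\mathcal N)=0\qquad(m\ge0).
\]
The group $\GL(T)$ acts trivially on $Y_0$. Its weights on the five
factors are at most $n-1$, $-c$, $2-c$, $-(e-n+1)$ and $0$. The sum of
these numbers is $2n-e-2c=-c<0$. So the groups vanish, and
$H^*_P(Y^\circ,\mathcal E)=H^*_P(Y,\mathcal E)=0$. Now \eqref{eq:H} gives
$\mathcal H=0$.
\end{proof}

\section{Closures of strata}\label{sec:strata}

We return to the setting of \S\ref{sec:quiver}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take for $X$ and $F$ two copies of $I\times\C^*$, carrying $V$ and $W$
respectively. The arrows are the components of $B$, $\alpha$, $\beta$.
For $x=(i,a\ve)\in X$ put $x^-=(i,a\ve^{-1})$. Then \eqref{eq:cpx}
defines a framed translation quiver with $u_x=u_{i,a}$, and
$x\mapsto x^-$ is a bijection of $X$.

Let $S\ne0$ be supported on $X$, and put $s_i=\sum_a\dim S_i(a)$. With
$\mathbf C$ the Cartan matrix, we have
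\[
 \sum_i s_i\sum_a u_{i,a}(S,0)=-{}^ts\,\mathbf C\,s<0 .
\]
So \eqref{eq:P} holds. Condition \eqref{eq:T} holds for
$\Lambda=\mu^{-1}(0)$ by \S\ref{sec:quiver}(a).
Theorem~\ref{thm:vanish} and Corollary~\ref{cor:omega} give
\begin{equation}\label{eq:H0}
 H^0(\N(V,W),\cO)=\bigl(\C[\bM^\bullet]/(\mu)\bigr)^{G_V},
\end{equation}
together with the vanishing of the higher cohomology of $\cO$ and
$\omega$.

The right hand side of \eqref{eq:H0} is a nonnegatively graded ring with
$\C$ in degree $0$. Hence $\N(V,W)$ is nonempty and connected. Being
nonsingular, it is irreducible, and \eqref{eq:H0} is a normal domain. It
remains to show that $\Nreg(V,W)\ne\emptyset$, for then $\pi$ is a
rational resolution.

Consider a locus as in \S\ref{sec:quiver}(b). Write
$u'_{i,a}=u_{i,a}(V',W)=u_{i,a}+n_a+n_{a\ve^2}$. The two expressions for
$d$ give
\[
 \dim\N(V,W)-\dim\N(V',W)=\sum_a n_a(u_{i,a\ve^{-2}}+u'_{i,a}).
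\]
The fiber has dimension
$\sum_a n_a(u_{i,a\ve^{-2}}+n_{a\ve^{-2}})$. So the locus, if nonempty,
has codimension $\sum_a n_a(u_{i,a}+n_a)$. This is positive unless all
$n_a$ vanish. Hence all $\tau_{i,a}$ are surjective at a general point of
$\N(V,W)$.

At such a point, consider the quotient of $V$ by the $B$-invariant
subspace generated by $\operatorname{Im}\alpha$. It is a module over the
preprojective algebra of type $ADE$, hence nilpotent. It is also spanned
by the images of the maps $B_{ij}$, so it is zero. Together with
stability, this says that the point is a simple representation of the
merged quiver of \S\ref{sec:vanish}. Its orbit is therefore closed and
free.
\end{proof}

\begin{Corollary}\label{cor:BGG}
For every $\ve\in\C^*$, the simple module $L(Q)$ occurs in the standard
module $M(P)$ if and only if $Q\le P$.
\end{Corollary}

\begin{proof}
Each $V$ in \eqref{eq:mult} gives an $l$-dominant pair. By
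Theorem~\ref{thm:A}, the closure of $\Nreg(V,W)$ is $\N_0(V,W)$, which
contains $0$. An intersection cohomology complex with constant
coefficients has a nonzero costalk at each point of its support. So every
term of \eqref{eq:mult} is positive.
\end{proof}

\section{Orbit closures}\label{sec:orbit}

Let $A$ be of finite representation type. A Morita equivalence changes
orbit closures only by passing to associated fiber bundles \cite{Bo91},
so we may assume that $A$ is basic. Let $P_i$ be the indecomposable
projective right modules and $L_i$ their simple quotients. For a graded
space $W=\bigoplus W_i$, let $\rep(A,W)$ be the scheme of module
structures on $W$ in which the $i$-th primitive idempotent is the
projection to $W_i$. The orbits are those of $G_W=\prod\GL(W_i)$. We
refer to \cite{ARS} for almost split sequences.

\subsection{The projective quotient algebra}
We describe the algebra of \cite{CBS} by complexes, and prove the
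properties that we use.

Let $\mathcal K$ be the homotopy category of bounded complexes of finite
dimensional $A$-modules. It is the bounded derived category of the
Auslander algebra of $A$. Every object is isomorphic to a {\it minimal\/}
complex, that is, one whose differentials lie in the radical of the
module category.

Let $X$ be the set of nonprojective indecomposable modules, and $F$ the
set of indices $i$. For $U\in X$ define two minimal complexes
\begin{align*}
 T_U&=[P_U\to U]&&\text{in degrees }0,1,\\
 \Sigma_U&=[\DTr U\to U^{\mathrm{mid}}\to U]&&\text{in degrees }-1,0,1.
\end{align*}
The first is the projective cover and the second is the almost split
sequence.

Put $\tHom(Y,Z)=\Hom_A(Y,Z)/\operatorname{rad}(Y,Z)$. For a module $Z$,
the complexes $\Hom_A(\Sigma_U,Z)$ and $\Hom_A(Z,\Sigma_U)$ are
resolutions of $\tHom(\DTr U,Z)$ and $\tHom(Z,U)$. Hence, for a minimal
complex $C$, taking one component of a chain map gives isomorphisms
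\begin{equation}\label{eq:AR}
\begin{split}
 \Hom_{\mathcal K}(\Sigma_U,C[j])&\cong\tHom(\DTr U,C^{j-1}),\\
 \Hom_{\mathcal K}(C,\Sigma_U[j])&\cong\tHom(C^{1-j},U).
\end{split}
\end{equation}

Let $\mathbf T=\bigoplus_iP_i\oplus\bigoplus_UT_U$. Its displayed
summands are indecomposable and pairwise nonisomorphic, and they generate
$\mathcal K$. As a complex, $\mathbf T$ is a surjection from a projective
module. Projectivity gives
$\Hom_{\mathcal K}(\mathbf T,\mathbf T[1])=0$, and surjectivity gives
$\Hom_{\mathcal K}(\mathbf T,\mathbf T[-1])=0$. So $\mathbf T$ is a
tilting complex. Put $\widehat A=\End_{\mathcal K}(\mathbf T)$. By
\cite{Ri} there is an equivalence
\[
 \Phi\colon\mathcal K\to D^b(\widehat A),\qquad
 H^j(\Phi C)=\Hom_{\mathcal K}(\mathbf T,C[j]).
\]
If $e$ is the idempotent of $\bigoplus P_i$, then $e\widehat Ae=A$.

For an $A$-module $M$, placed in degree $0$, the object $\Phi M$ is a
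module. Its restriction to $e\widehat Ae$ is $M$, and its component at
$U$ is
\begin{equation}\label{eq:hat}
 (\Phi M)_U=\operatorname{Coker}\bigl(\Hom_A(U,M)\to\Hom_A(P_U,M)\bigr).
\end{equation}
By \eqref{eq:hat} and \eqref{eq:AR}, $\Phi L_i$ and $\Phi\Sigma_U$ are
one-dimensional modules, supported at $i$ and at $U$. They are thus all
the simple $\widehat A$-modules. Taking extensions, we see that every
finite dimensional $\widehat A$-module is $\Phi C$ for a minimal complex
$C$ in degrees $-1,0,1$ with cohomology only in degree $0$. In particular
$\widehat A$ has global dimension at most $2$.

Write $\widehat A=\kk\Gamma/\mathfrak i$, where $\Gamma$ is its quiver,
with vertex set $X\sqcup F$. Let $\mathfrak j$ be the ideal generated by
the arrows. Arrows $z\to z'$ are dual to $\Ext^1$ between the simple
modules at $z$ and $z'$, and
$\mathfrak i/(\mathfrak i\mathfrak j+\mathfrak j\mathfrak i)$ is dual to
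$\Ext^2$ between simple modules \cite{Bo83}. The map from this space to
$\mathfrak j^2/\mathfrak j^3$ is dual to the Yoneda product. Let $X'$
consist of those $U\in X$ for which $\DTr U$ is not projective, and put
$U^-=\DTr U$ for them.

\begin{Lemma}\label{lem:trans}
The space
$\mathfrak i/(\mathfrak i\mathfrak j+\mathfrak j\mathfrak i)$ has a basis
consisting of one relation $\rho_U$ from $U$ to $U^-$ for each $U\in X'$.
The quadratic parts of the $\rho_U$ make $\Gamma$ a framed translation
quiver satisfying \eqref{eq:P}.
\end{Lemma}

\begin{proof}
For degree reasons there is no $\Ext^2$ between simple modules if one of
them is $\Phi L_i$. By \eqref{eq:AR},
$\Hom_{\mathcal K}(\Sigma_U,\Sigma_{U'}[2])=\tHom(\DTr U,U')$. This proves
the first assertion.

There are no loops, since $\Hom_{\mathcal K}(L_i,L_i[1])=0$ and $\DTr U$
is not a summand of $U^{\mathrm{mid}}$. For $U\in X'$ and a minimal
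complex $C$, the composition
\[
 \Hom_{\mathcal K}(\Sigma_U,C[1])\times
 \Hom_{\mathcal K}(C,\Sigma_{U^-}[1])\to
 \Hom_{\mathcal K}(\Sigma_U,\Sigma_{U^-}[2])
\]
is identified by \eqref{eq:AR} with the perfect pairing
$\tHom(U^-,C^0)\times\tHom(C^0,U^-)\to\kk$. When $\Phi C$ runs over the
simple modules, this is the required nondegeneracy of the quadratic part
of $\rho_U$.

Let $V$ be the graded space of a module $\Phi C$. Then $-u_U(V)$ is the
Euler characteristic of $\Ext^*(\Phi\Sigma_U,\Phi C)$. So \eqref{eq:AR}
gives
\begin{equation}\label{eq:u}
 u_U(V)=\sum_p(-1)^p\dim\tHom(\DTr U,C^p).
\end{equation}
Let $S\ne0$ be supported on $X$, and take
$C=\bigoplus\Sigma_U\otimes S_U$. This is a nonsplit short exact
sequence. Suppose all $u_U(S)\ge0$. By \eqref{eq:u}, every noninjective
indecomposable module occurs in $C^0$ at least as often as in
$C^{-1}\oplus C^1$. So we can write
\[
 C^{-1}\oplus C^1\cong Z\oplus E,\qquad C^0\cong Z\oplus Y
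\]
with $E$ injective. Left exactness of $\Hom_A(L_i,-)$ gives
$\dim\Hom_A(L_i,Y)\le\dim\Hom_A(L_i,E)$ for all $i$. Hence $Y$ embeds
into $E$, and $Y\cong E$ by dimension. Then
$C^0\cong C^{-1}\oplus C^1$, which forces the sequence to split. This
contradiction proves \eqref{eq:P}.
\end{proof}

\subsection{The resolution}
Fix $M$. Let $V$ be the graded space of $\Phi M$, and let $W$ be its part
supported on $F$. Let $\Lambda\subset\bM(V)$ be the scheme of
$\widehat A$-modules.

\begin{Lemma}\label{lem:hyp}
The scheme $\Lambda$ is open and closed in $\rho^{-1}(0)$, and all
hypotheses of Corollary~\ref{cor:omega} hold. The module $\Phi M$ is
stable.
\end{Lemma}

\begin{proof}
We have
$\mathfrak i=(\rho)+\mathfrak i\mathfrak j+\mathfrak j\mathfrak i$, and
$\mathfrak i$ contains a power of $\mathfrak j$. Iterating, we get
$\mathfrak i=(\rho)+\mathfrak i^2$. So the ideal of $\Lambda$ in
$\kk[\rho^{-1}(0)]$ equals its square, and $\Lambda$ is open and closed.
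Its points are nilpotent.

Since the global dimension is at most $2$, the minimal bimodule
resolution of $\widehat A$ has three terms, indexed by the vertices, the
arrows and the relations $\rho_U$ \cite{BuK}. Consequently the cokernel of
$d\rho$ at a module $\Phi C$ is $\Ext^2(\Phi C,\Phi C)$. Suppose that
$\Phi C$ is stable, with $C$ minimal. By \eqref{eq:AR}, $C^{-1}$ has no
summand $\DTr U$, so it is injective. The monomorphism $C^{-1}\to C^0$
then splits, and minimality gives $C^{-1}=0$. Hence
$\Hom_{\mathcal K}(C,C[2])=0$. This proves \eqref{eq:T}.

By \eqref{eq:u}, $u_U(V)$ is the multiplicity of $\DTr U$ in $M$, so it is
nonnegative. By \eqref{eq:AR}, $\Phi\Sigma_U$ is neither a submodule nor a
quotient of $\Phi M$. So $\Phi M$ is stable, and each $V_U$ is spanned by
the images of the arrows ending at $U$. This gives \eqref{eq:in}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
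Let $\M=\Lambda^\st/G_V$. Restriction to $e\widehat Ae$ defines a
$G_W$-equivariant morphism $\M\to\rep(A,W)$. By Lemma~\ref{lem:hyp} and
Corollary~\ref{cor:omega}, $H^0(\M,\cO)$ is a quotient of $R$.

By Donkin's theorem \cite{Do94}, invariants of quiver representations are
generated by coefficients of characteristic polynomials of oriented
cycles. Apply it to the merged quiver. We find that $R$ is generated by
such coefficients for cycles inside $X$, together with matrix entries of
paths from $F$ to $F$. The former vanish on $\M$, because $\M$ is reduced
and its points are nilpotent. The latter come from $\rep(A,W)$. Therefore
\[
 Z=\Spec H^0(\M,\cO)
\]
is a reduced closed $G_W$-invariant subscheme of $\rep(A,W)$. The morphism
$\pi\colon\M\to Z$ is projective, with $\pi_*\cO=\cO$.

Each connected component of $Z$ contains a closed orbit, and the
semisimple module gives the only closed orbit of $\rep(A,W)$. So $Z$ is
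connected. Hence the nonsingular variety $\M$ is irreducible.

We have $\Ext^1(\Phi M,\Phi M)=\Hom_{\mathcal K}(M,M[1])=0$. So the
$G_W$-orbit of $\Phi M$ is open, hence dense, in $\M$. It follows that
$Z=\overline{O_M}$ and
\[
 \dim\M=\dim G_W-\dim\End(\Phi M)=\dim G_W-\dim\End_A(M)=\dim Z .
\]
Since $\pi_*\cO=\cO$, the morphism $\pi$ is birational. It is a rational
resolution by Corollary~\ref{cor:omega}.
\end{proof}

\section{Defining equations}\label{sec:eq}

In this section $\operatorname{char}\kk=0$. Consider a finite quiver with
a dimension vector and a total order on its vertices which increases
along arrows. By a {\it rank condition\/} we mean a pair $(\Theta,r)$ of
the following kind. The rows and columns of the matrix $\Theta$ are
labelled by vertices, and every column label precedes every row label.
Each entry is a linear combination of paths from its column label to its
row label. The ideal of $(\Theta,r)$ is generated by the minors of size
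$r+1$ of the block matrix obtained by evaluating $\Theta$ on the generic
representation.

To {\it eliminate\/} a vertex $x$ means to delete it and to add one arrow
for each path of length two through $x$.

\begin{Lemma}\label{lem:elim}
Let $\mathfrak a\subset\kk[\bM]$ be a sum of ideals of rank conditions.
Then $\Spec(\kk[\bM]/\mathfrak a)^{\GL(V_x)}$ is the subscheme of the
representation space of the quiver with $x$ eliminated, defined by the
following rank conditions:
\begin{enumerate}
\item the matrix of the new arrows, with $r=\dim V_x$;
\item the given conditions, in which each row labelled $x$ is replaced by
its composites with all arrows starting at $x$, and each column labelled
$x$ by its composites with all arrows ending at $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $\mathfrak a=0$ this is the first and second fundamental theorem for
$\GL(V_x)$. As taking invariants is exact, it remains to find the
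invariants in the ideal of one condition $(\Theta,r)$. Let $Y$ and $Y'$ be
the source and target of the block matrix. The ideal is the image of the
equivariant map
\begin{gather*}
 \kk[\bM]\otimes Y^{\otimes(r+1)}\otimes(Y^{\prime*})^{\otimes(r+1)}
 \to\kk[\bM],\\
 f\otimes(v_q)\otimes(\xi_p)\mapsto
 f\det\bigl(\langle\xi_p,\Theta v_q\rangle\bigr).
\end{gather*}
The vertex $x$ cannot label both a row and a column. Suppose it labels no
column. By the first fundamental theorem, the invariants in the source
are generated over $\kk[\bM]^{\GL(V_x)}$ by tensors in which each $\xi_p$
lying in a copy of $V_x^*$ is a linear form composed with an arrow
starting at $x$. Their images are combinations of the minors in~(2), and
all those minors occur. The other case is dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We keep the notation of \S\ref{sec:orbit}. By \eqref{eq:AR}, an arrow
$U\to U'$ of $\Gamma$ gives an irreducible map $\DTr U\to U'$, and hence
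an irreducible map $U'\to U$. There are no arrows inside $F$, and a path
$U\to i\to U'$ has $U'=L_i=\DTr U$. So an oriented cycle of $\Gamma$ would
give one in the Auslander-Reiten quiver. Thus $\Gamma$ has no oriented
cycles, and $\mathfrak i=(\rho)$. Theorem~\ref{thm:vanish}(2) and the
proof of Theorem~\ref{thm:B} give
\[
 \kk[\overline{O_M}]=\bigl(\kk[\bM]/(\rho)\bigr)^{G_V}.
\]

Regard each $\rho_U$ as a rank condition with $r=0$, and eliminate the
vertices of $X$ one at a time. The final quiver has path algebra
$e(\kk\Gamma)e$, and $\rep(A,W)$ is a closed subscheme of its
representation space. By Lemma~\ref{lem:elim}, $\overline{O_M}$ is defined
as a scheme by conditions of two kinds.

Those coming from the $\rho_U$ have entries in $e\mathfrak ie$. They hold
identically on $\rep(A,W)$.

The others are $(\Theta_U,\dim V_U)$ for $U\in X$, and $\dim V_U=r_U$ by
\eqref{eq:hat}. The matrix $\Theta_U$ is the product of a column of paths
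starting at $U$ and a row of paths ending at $U$. Its image over
$\widehat A$ is thus a morphism $P\to P'$ of projective $A$-modules which
factors through $T_U$ in $\mathcal K$. A chain map $P\to T_U$ is a map
into the kernel of $P_U\to U$, so it lifts through $f_U$. Hence
$P\to P'$ factors through $f_U$. On $\rep(A,W)$ the block matrix of
$\Theta_U$ therefore factors through $\Hom_A(f_U,M')$.

By the Cauchy-Binet formula, the ideal of $\overline{O_M}$ is contained in
the ideal generated by the minors of size $r_U+1$ of the matrices
$\Hom_A(f_U,M')$. These minors vanish on $O_M$, which gives the opposite
inclusion.
\end{proof}

\section{Conjecture}\label{sec:conj}

The exactness of invariants was used throughout \S\ref{sec:eq}, and we
have not proved Theorem~\ref{thm:C} in positive characteristic. Also, our
argument makes no use of Frobenius splittings, which give the usual proofs
for Schubert varieties \cite{BK}. The analogy in the introduction suggests
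the following.

\begin{Conjecture}
Let $\operatorname{char}\kk>0$. Then Theorem~\ref{thm:C} still holds, and
every orbit closure over an algebra of finite representation type is
strongly $F$-regular.
\end{Conjecture}

\end{document}
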